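\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\tc}{\tilde\chi}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{The bi-Carleson operator in the full range of exponents}
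\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bi-Carleson operator maps $L^{p_1}\times L^{p_2}$ to $L^r$ whenever $1<p_1,p_2\le\infty$ and $1/r=1/p_1+1/p_2>0$. This removes the restriction $r>2/3$ of Muscalu, Tao and Thiele. In particular, the bilinear Hilbert transform is bounded in the whole conjectured range $r>1/2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the exponents for which the bi-Carleson operator is bounded. We begin with the two classical operators that it contains. Write $e(x):=e^{2\pi ix}$. The Carleson operator
\[
\cC f:=\sup_N|S_Nf|,\qquad S_Nf(x):=\int_{\xi<N}\hat f(\xi)e(x\xi)\,d\xi,
\]
is bounded on $L^p(\R)$ for $1<p<\infty$ by \cite{carleson}, \cite{hunt}. Next, put
\[
T_N(f_1,f_2)(x):=\int_{\xi_1<\xi_2<N}\hat f_1(\xi_1)\hat f_2(\xi_2)e(x(\xi_1+\xi_2))\,d\xi_1d\xi_2 .
\]
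The operator $B:=T_\infty$ is a linear combination of the product $f_1f_2$ and the bilinear Hilbert transform $\mathrm{p.v.}\int f_1(x+t)f_2(x-t)\,dt/t$. The bi-Carleson operator is
\[
T(f_1,f_2):=\sup_N|T_N(f_1,f_2)|.
\]
The following is due to Lacey and Thiele for $B$, and to Muscalu, Tao and Thiele for $T$.

\begin{theorem}[\cite{lt1}, \cite{lt2}, \cite{mtt2}]\label{known}
$B$ and $T$ map $L^{p_1}\times L^{p_2}\to L^r$ if $1<p_1,p_2\le\infty$, $1/r=1/p_1+1/p_2$ and $2/3<r<\infty$.
\end{theorem}

These estimates for $T$ first appeared in \cite{mtt1}, for a Walsh model built from arbitrary collections of quartiles. The variational strengthening in \cite{dmt} also requires $r>2/3$.

For sums over arbitrary collections of tiles, Walsh or Fourier, a single-scale example rules out $r<2/3$; see \cite[\S2.2]{lacey}. To pass this threshold one must therefore return from the model of \cite{mtt1} to the operator itself. For $B$, Di Plinio \cite{dp} and Hu \cite{hu} recently obtained weak type bounds at $r=2/3$. Alves and Grafakos \cite{ag} disproved restricted weak type $(1,1,1/2)$, and they record the range $1/2<r\le2/3$ as open. Our main theorem settles this range for both operators.

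\begin{theorem}\label{main}
Let $1<p_1,p_2\le\infty$ and $1/r=1/p_1+1/p_2>0$. Then
\[
\|T(f_1,f_2)\|_r\le C_{p_1,p_2}\|f_1\|_{p_1}\|f_2\|_{p_2}.
\]
In particular, the same bound holds for the bilinear Hilbert transform.
\end{theorem}

Neither exponent can be taken equal to $1$. Indeed, if $f_1$ tends to a Dirac mass at $0$, then $B(f_1,f_2)(x)$ tends to $cf_2(2x)/x$ for $x\neq0$. A bound with $p_1=1$ would thus force $1/x\in L^1$, and similarly for $p_2=1$.

The main new estimate is Theorem \ref{key}. To prove it we regard $B$ as a triangular form, so that the input functions become kernels in two variables. Such a form is controlled by Schatten norms, with exponents just below $4$ for the first two kernels and exponent $2$ for the third. The $S^4$ norm of a sparse kernel is about as small as its density, unless the kernel concentrates on a product set. We remove such sets scale by scale. On a pair of removed sets the third kernel can be restricted too, and this compensates for the concentration.

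Several ideas come from elsewhere.
\begin{itemize}
\item The embedding of $B$ in the triangular Hilbert transform is well known; see \cite{ktz}. Bounds for that transform, and for the absolute sum of its dyadic pieces, were recently proved by OpenAI \cite{oai1}, \cite{oai2}. Proposition \ref{abstract} is a variant with Schatten norms and scale-dependent kernels. We prove it in full, but claim no priority for the use of a matrix trace energy, which we understand to originate in those preprints.
\item The dichotomy between spread kernels and dense product sets is in the spirit of \cite{km}, \cite{klm}, \cite{afklm}.
\item The splitting of $T$ into three parts, and the decoupling of the two families of tiles behind Lemmas \ref{adjoint} and \ref{remainder}, come from \cite{mtt1}, \cite{mtt2}.
\end{itemize}
The standard tree lemmas of time-frequency analysis are recalled with references in Section \ref{trees}.

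\section{Interpolation}

In this section we reduce Theorem \ref{main} to a local estimate. For the rest of the paper we fix $0<\epsilon<1/10$ and $0<\delta_1,\delta_2\le1/2$, and set
\[
\delta:=\delta_1\delta_2,\qquad L:=\delta^{-\epsilon}.
\]
Constants implied by $\lesssim$ may depend on $\epsilon$ and on fixed exponents. In expressions $L^C$, the exponent $C$ is always absolute. We write $M$ for the Hardy--Littlewood maximal operator, $c(I)$ for the center of an interval, and $\tc_I(x):=(1+|x-c(I)|/|I|)^{-1}$.

\begin{theorem}\label{local}
Let $f_1,f_2$ be smooth functions with
\begin{equation}\label{hyp}
|f_i|\le\one_{[0,1]},\qquad \|f_i\|_1\le\delta_i .
\end{equation}
Then there is a set $G\subset[0,1]$ with $|[0,1]\setminus G|\lesssim1/L$ and $\int_GT(f_1,f_2)\lesssim L^C\delta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{local}]
Fix $1<p<2$. We first show that for each $\gamma>0$ there is a $K$ with
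\begin{equation}\label{measure}
|\{x\in[0,1]:T(f_1,f_2)(x)>K\|f_1\|_p\|f_2\|_p\}|\le\gamma
\end{equation}
for all smooth $f_i$ supported in $[0,1]$. Normalize $\|f_i\|_p=1$ and take $n_0\geq2$. A smooth partition of unity in $|f_i|$ gives finite sums $f_i=\sum_{n\ge n_0}2^nf_{i,n}$ with
\[
|f_{i,n}|\le\one_{[0,1]},\qquad \|f_{i,n}\|_1\le2^{-n-(p-1)(n-n_0)}.
\]
Apply Theorem \ref{local} and Chebyshev's inequality to each pair of pieces, with $\epsilon$ so small that $p(1-(C+1)\epsilon)>1$. The resulting bounds are summable, and the exceptional sets have total measure $O(2^{-2\epsilon n_0})$. This gives \eqref{measure}.

We now use the random translation argument of Stein \cite{stein}. Let $f_i\in C_c^\infty$ with $\|f_i\|_p=1$, and let $E\subset\{T(f_1,f_2)>\lambda\}$ be compact with $|E|>0$. We claim that $\lambda\lesssim|E|^{-2/p}$. After a translation and a dilation, $E$ and both supports lie in $[0,1/2]$. Let $n:=\lceil1/|E|\rceil$. A random choice gives $t_1,\dots,t_n\in[0,1/2]$ with $|\bigcup_j(E+t_j)|\gtrsim1$. With independent random signs, put
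\[
F_i:=\sum_j\varepsilon_{ij}f_i(\cdot-t_j),\qquad\text{so that}\qquad \E\|F_i\|_p^p\le n.
\]
Let $x\in E+t_j$. By bilinearity of $T_N$, whatever the other signs are, one of the four choices of $(\varepsilon_{1j},\varepsilon_{2j})$ gives $T(F_1,F_2)(x)>\lambda$. Hence the expected measure of $[0,1]\cap\{T(F_1,F_2)>\lambda\}$ is $\gtrsim1$. For small $\gamma$ this contradicts \eqref{measure} unless $\lambda\lesssim n^{2/p}$, which proves the claim.

Thus $T$ maps $L^p\times L^p\to L^{p/2,\infty}$ for every $1<p<2$. Linearize the supremum and interpolate with Theorem \ref{known}, using the multilinear Marcinkiewicz theorem \cite{gllz}. This gives all $1<p_1,p_2<\infty$. The cases with some $p_i=\infty$ are contained in Theorem \ref{known}.
\end{proof}

It remains to prove Theorem \ref{local}. From now on $f_1,f_2$ satisfy \eqref{hyp}.

\section{The model operators}

Since $\hat f_i\in L^1$, up to a uniform error $\delta$ we may replace $T$ by $|T_{N(x)}|$, where $N(\cdot)$ takes finitely many values.

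Consider a dyadic phase plane, translated in space and in frequency and dilated. A \emph{tile} is a rectangle $P=I_P\times\omega_P$ of area one in this plane, and $\omega_{P_1},\omega_{P_2}$ are the lower and upper halves of $\omega_P$. Fix a nonzero Schwartz function $\phi$ with $\hat\phi$ supported in $[-1/10,1/10]$, and put
\[
\phi_P(x):=|I_P|^{-1/2}\phi\big((x-c(I_P))/|I_P|\big)\,e(c(\omega_{P_1})x).
\]

For the bilinear part we use continuous parameters $Q=(z,\zeta,\ell)\in\R^2\times(0,\infty)$, with $dQ=dz\,d\zeta\,d\ell$. Let $\hat\varphi\ge0$ be a nonzero even bump function supported in $[-c_0,c_0]$, where $c_0$ is sufficiently small. Put
\begin{gather*}
\varphi_Q(x)=\varphi_{z,\zeta,\ell}(x):=\ell^{-1}\varphi((x-z)/\ell)\,e(\zeta(x-z)),\\
a_1(Q):=\langle f_1,\varphi_{z,(\zeta-1/\ell)/2,\ell}\rangle,\qquad
a_2(Q):=\langle f_2,\varphi_{z,(\zeta+1/\ell)/2,\ell}\rangle .
\end{gather*}
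For a measurable set $\cQ$ let $B_\cQ:=\int_\cQ a_1a_2\,\varphi_Q\,dQ$. With $u:=\ell(\xi_2-\xi_1)$ and $v:=\ell(\xi_1+\xi_2-\xi_3)$ one computes
\begin{equation}\label{symbol}
\ell\int a_1a_2\langle\varphi_Q,f_3\rangle\,d\zeta
=\int\hat f_1(\xi_1)\hat f_2(\xi_2)\overline{\hat f_3(\xi_3)}\,e(vz/\ell)\,\mu(u,v)\,d\xi .
\end{equation}
Here $\mu\ge0$ is smooth, $\mu(1,0)>0$, and $\mu$ is supported within $O(c_0)$ of $(1,0)$.

Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $w_P(\cdot,N)$ be the result of applying the multiplier $\chi(|I_P|(\xi-c(\omega_P)))$ to $S_Nf_2$. Our model operators are
\begin{align*}
T'(x)&:=\sum_P\langle B_{\{\ell\ge|I_P|\}},\phi_P\rangle\,\phi_P(x)\,\one_{\omega_{P_2}}(2N(x)),\\
T''(x)&:=\sum_P\langle f_1,\phi_P\rangle\,\phi_P(x)\,w_P(x,N(x))\,\one_{\omega_{P_2}}(N(x)).
\end{align*}
Average over the translations and dilations of the plane as in \cite{lt3}. Up to positive constants, this gives the bilinear multipliers $m'(\xi_1-N,\xi_2-N)$ and $m''(\xi_1-N,\xi_2-N)$, where
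\begin{align*}
m'(\xi)&=\int_0^\infty\!\!\int_{1/4}^{3/4}|\hat\phi(v+t(\xi_1+\xi_2))|^2\,dv\int_t^\infty\mu(\ell(\xi_2-\xi_1),0)\,\frac{d\ell}\ell\,\frac{dt}t,\\
m''(\xi)&=\one_{\xi_2<0}\int_0^\infty\!\!\int_{1/4}^{3/4}|\hat\phi(v+t\xi_1)|^2\,\chi(v-\tfrac14+t\xi_2)\,dv\,\frac{dt}t .
\end{align*}
Both symbols are homogeneous of degree zero. The first is smooth off the ray $\xi_1=\xi_2\le0$, and near this ray it is a positive multiple of $\one_{\xi_1<\xi_2}$. The second is smooth off the ray $\xi_1\le0=\xi_2$, and near this ray it is a positive multiple of $\one_{\xi_2<0}$. So for suitable constants,
\[
m''':=\one_{\xi_1<\xi_2<0}-c'm'-c''m''
\]
is homogeneous and smooth away from the origin. The operator $T'''$ with symbol $m'''(\xi_1-N(x),\xi_2-N(x))$ is covered by a theorem of Li and Muscalu.

\begin{theorem}[\cite{lm}]\label{lim}
Suppose $|\partial^\alpha m(\xi)|\lesssim|\xi|^{-|\alpha|}$ for sufficiently many $\alpha$. Then the supremum over $\vec N\in\R^2$ of the absolute values of the bilinear multiplier operators with symbols $m(\cdot-\vec N)$ maps $L^{p_1}\times L^{p_2}\to L^r$ for $1<p_1,p_2\le\infty$ and $1/r=1/p_1+1/p_2>0$.
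\end{theorem}

It thus suffices to estimate $T'$ and $T''$ on a set $G$ that does not depend on the phase plane. By dominated convergence, at the price of another error $\delta$, we restrict $|I_P|$ and $\ell$ to a compact range $[2^{-k_0},2^{k_0}]$. No constant will depend on $k_0$, and we may treat the collection of tiles as finite.

We now state the estimate that takes us below $2/3$. Let $h_\ell:=\ell^{-1}(\one_{[0,\ell/2)}-\one_{[-\ell/2,0)})$. For $z,s\in\R$ put
\[
\lambda_\ell(z,s):=\int_{\R^3}f_1(2x_1+x_2)f_2(-x_2-2x_3)f_3(x_1-x_3)\prod_{i=1}^3h_\ell(x_i-y_i)\,dx,
\]
where $y$ is any point with $y_1-y_3=z$ and $y_1+y_2+y_3=s\ell$. The choice of $y$ does not matter, because the three linear forms are invariant in the direction $(1,-2,1)$.

\begin{theorem}\label{key}
Let $f_1,f_2$ be measurable and satisfy \eqref{hyp}. There is a set $G_0\subset[0,1]$ with $|[0,1]\setminus G_0|\lesssim1/L$ such that the following holds. For all $|f_3|\le1$, $\nu\in[1,2]$ and $R\ge1$, with $\ell_k:=\nu2^k$,
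\begin{gather}
\sum_{k\ge-k_0}\int_{|s|\le R}\int_\R|\lambda_{\ell_k}(z,s)|\,dz\,ds\lesssim R^3,\label{crude}\\
\sum_{k\ge-k_0}\int_{|s|\le L}\int_{\dist(z,G_0)\le2L\ell_k}|\lambda_{\ell_k}(z,s)|\,dz\,ds\lesssim L^C\delta.\label{sharp}
\end{gather}
\end{theorem}

The proof is given in Section \ref{keyproof}. We will use the theorem through the following consequence.

\begin{corollary}\label{goodB}
Let $G\subset G_0$ and $\cG:=\{Q:\dist(z,G)\le L\ell\}$. Then $\|B_\cG\|_1\lesssim L^C\delta$.
\end{corollary}

\begin{proof}
Test against a Schwartz function $|f_3|\le1$. The form $\lambda_\ell(z,s)$, with $\bar f_3$ in place of $f_3$, equals the right side of \eqref{symbol} with $\mu$ replaced by
\[
e(-us)\,\hat h_1(u-v)\hat h_1(u)\hat h_1(u+v).
\]
Since $\hat h_1$ vanishes only at even integers, this product does not vanish on the support of $\mu$. Divide $\mu$ by the three factors $\hat h_1$ and apply Fourier inversion. This shows that \eqref{symbol} equals
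\[
\iint c(s,w)\,\lambda_\ell(z+w\ell,s)\,ds\,dw
\]
for a fixed Schwartz function $c$. Integrate against $dz\,d\ell/\ell$ over $\cG$, writing $\ell=\nu2^k$. Use \eqref{sharp} when $|s|,|w|\le L$. By \eqref{crude} and the rapid decay of $c$, the rest is $O(L^{-1/\epsilon})=O(\delta)$.
\end{proof}

\section{Trees and tile norms}\label{trees}

A \emph{tree} $\bT$ with top $(I_\bT,\xi_\bT)$ is a set of tiles with $I_P\subset I_\bT$ and $\xi_\bT\in\omega_P$. It is a \emph{$2$-tree} if $\xi_\bT\in\omega_{P_2}$ for all $P\in\bT$. For a sequence $a=(a_P)$ and a set $E$, let
\[
\size(a):=\sup_{2\text{-trees }\bT}\Big(\frac1{|I_\bT|}\sum_{P\in\bT}|a_P|^2\Big)^{1/2},\qquad
\mass(P):=\sup_{P'}\frac1{|I_{P'}|}\int_{E\cap N^{-1}(\omega_{P'})}\tc_{I_{P'}}^{10}.
\]
The last supremum is over tiles with $I_{P'}\supset I_P$ and $\omega_{P'}\subset\omega_P$. Given $|g|\le\one_E$, put $b_P:=\int g\,\phi_P\,\one_{\omega_{P_2}}(N)$. When we treat $T'$, the function $N$ is replaced by $2N$ in these definitions.

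The next lemma is standard. See \cite{lt3}, and \cite[Lemma 7.8]{mtt0} for the last assertion in (ii).

\begin{lemma}\label{standard}
\begin{enumerate}
\item[(i)] The tiles of mass $\sim\eta$ are a union of trees with $\sum|I_\bT|\lesssim|E|/\eta$.
\item[(ii)] Let $a_P=\langle f,\phi_P\rangle$ on some collection of tiles, and let $\sigma>0$. After removing trees with $\sum|I_\bT|\lesssim\sigma^{-2}\|f\|_2^2$, one has $\size(a)\le\sigma$. Also $\size(a)\lesssim\sup_P\inf_{I_P}Mf$.
\item[(iii)] For any sequence $a$ and any tree of tiles of mass $\lesssim\eta$, one has $\sum_{P\in\bT}|a_Pb_P|\lesssim\eta\,\size(a)|I_\bT|$.
\end{enumerate}
\end{lemma}

The proof of (iii) uses only two properties of the packets appearing in $b_P$. The first is the bound $|\phi_P|\lesssim|I_P|^{-1/2}\tc_{I_P}^D$ for large $D$. The second is that, for the tiles with $\xi_\bT\in\omega_{P_2}$, the Fourier supports lie in $\xi'-[c,C]/|I_P|$ for a fixed $\xi'$. We will also apply (iii) to other packets with these two properties.

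Now take $E=[0,1]$, and for dyadic $\eta\lesssim1$ let $\bP_\eta$ be the set of tiles of mass in $(\eta/2,\eta]$.

\begin{corollary}
For every sequence $a$, function $f$ and interval $I$,
\begin{gather}
\sum_{P\in\bP_\eta}|a_Pb_P|\lesssim\size(a),\qquad
\sum_{P\in\bP_\eta}|\langle f,\phi_P\rangle b_P|\lesssim\eta^{1/2}\|f\|_2,\label{forest}\\
\sum_{P\in\bP_\eta,\ |I_P|\le|I|}|\langle f,\phi_P\rangle b_P|\lesssim\eta^{1/2}|I|^{1/2}\|\tc_I^{-2}f\|_2.\label{forestloc}
\end{gather}
\end{corollary}

\begin{proof}
The first bound follows from (i) and (iii). For general $E$, Lemma \ref{standard} bounds the sum of $|\langle f,\phi_P\rangle b_P|$ over the tiles of mass $\lesssim\eta$ by
\[
\sum_{\eta'\lesssim\eta}\sum_\sigma\sigma\eta'\min\big(|E|/\eta',\sigma^{-2}\|f\|_2^2\big)\lesssim(\eta|E|)^{1/2}\|f\|_2 ,
\]
with $\eta',\sigma$ dyadic. This gives the second bound.

In \eqref{forestloc} we may assume that $f$ is supported in $I$, by summing over translates of $I$. The part of $g$ in $3I$ is handled by the last display. For the other part, fix $I_P$ and sum over $\omega_P$. We have
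\[
\sum|b_P|^2\lesssim\eta\int|g|\tc_{I_P}^D,\qquad \sum|\langle f,\phi_P\rangle|^2\lesssim\int|f|^2\tc_{I_P}^D .
\]
Since the supports are separated, the scale $|I_P|=t$ contributes $O((t/|I|)\eta^{1/2}|I|^{1/2}\|f\|_2)$, which is summable.
\end{proof}

The counterpart of a tree for the parameters $Q$ is a \emph{tent}
\[
\mathbb T(I,\xi):=\{Q:\ z\in I,\ \ell\le|I|,\ \ell|\zeta-\xi|\le10\}.
\]
Let $(j_1,j_2,j_3):=(1,-1,0)$, and for a function $a(Q)$ define
\[
\size_i(a):=\sup|a|+\sup_{I,\xi}\Big(\frac1{|I|}\int_{\mathbb T(I,\xi)\cap\{|\ell(\zeta-\xi)-j_i|\ge1/100\}}|a|^2\,dQ\Big)^{1/2}.
\]
Each point of a tent is excluded for at most one index $i$. Hence, for any three functions,
\begin{equation}\label{tent}
\int_{\mathbb T(I,\xi)}|a\,a'a''|\,dQ\lesssim|I|\size_1(a)\size_2(a')\size_3(a'').
\end{equation}

The following facts are also standard. Part (i) is the embedding theorem \cite[Theorem 5.1]{dt}. Part (ii) follows from that theorem and \eqref{tent}. Part (iii) is the continuous form of the John--Nirenberg bound in Lemma \ref{standard}(ii).

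\begin{lemma}\label{standard2}
\begin{enumerate}
\item[(i)] $\size_i(a_i)\lesssim1$ for $i=1,2$. For each $\sigma>0$ there is a union $\cE$ of tents with $\sum|I|\lesssim\sigma^{-2}$ and $\size_1(a_1\one_{\cE^c})\le\sigma$.
\item[(ii)] $\|B_\cQ\|_2\lesssim1$ for every $\cQ$.
\item[(iii)] If $\cG=\{Q:\dist(z,G)\le L\ell\}$, then $\size_i(a_i\one_\cG)\lesssim L\sup_GMf_i$.
\end{enumerate}
\end{lemma}

The next two lemmas deal with the constraint $\ell\ge|I_P|$, which couples $P$ and $Q$ in $T'$.

\begin{lemma}\label{adjoint}
Let $a_3(Q):=\sum_{P\in\bP_\eta,\ |I_P|\le\ell}\langle\varphi_Q,\phi_P\rangle b_P$. Then $\size_3(a_3)\lesssim\eta^{1/2}$.
\end{lemma}

\begin{proof}
The supremum is bounded by \eqref{forestloc} with $f=\varphi_Q$. For the quadratic part, let $\psi(Q)$ have $L^2$ norm one and be supported in $\mathbb T(I,\xi)\cap\{\ell|\zeta-\xi|\ge1/100\}$. Put
\[
f:=\int\psi\varphi_Q\,dQ,\qquad f_{\ge t}:=\int_{\ell\ge t}\psi\varphi_Q\,dQ,\qquad f^t:=\int_{10^{-4}t\le\ell<t}\psi\varphi_Q\,dQ .
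\]
Then $\int\psi a_3\,dQ=\sum_P\langle f_{\ge|I_P|},\phi_P\rangle b_P$.

Only tiles with $|I_P|\le|I|$ and $\dist(\xi,\omega_P)\le11/|I_P|$ contribute. Such a $\phi_P$ is orthogonal to the packets in $f$ with $\ell<10^{-4}|I_P|$. Taking random signs $\varepsilon_t$ indexed by the scales of the tiles, we get
\[
|\langle f_{\ge|I_P|},\phi_P\rangle|=|\langle f-f^{|I_P|},\phi_P\rangle|\le|\langle f,\phi_P\rangle|+\E\Big|\Big\langle\sum_t\varepsilon_tf^t,\phi_P\Big\rangle\Big|.
\]
The packets involved are lacunary about $\xi$, hence almost orthogonal. So both $f$ and $\sum\varepsilon_tf^t$ satisfy $\|\tc_I^{-2}\cdot\|_2\lesssim1$. Now apply \eqref{forestloc}.
\end{proof}

\begin{lemma}\label{remainder}
Let $r_P^\cQ:=\langle B_{\cQ\cap\{\ell<|I_P|\}},\phi_P\rangle$. Then
\[
\size(r^\cQ)\lesssim\sigma:=\size_1(a_1\one_\cQ)\size_2(a_2\one_\cQ).
\]
\end{lemma}

\begin{proof}
Let $\bT$ be a $2$-tree and $\sum_\bT|c_P|^2=1$. Put $u_t:=\sum_{|I_P|=t}c_P\phi_P$ and $u:=\sum_tu_t$. By duality we must show that
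\[
\int_\cQ|a_1a_2a_3|\,dQ\lesssim\sigma|I_\bT|^{1/2},\qquad\text{where } a_3(Q):=\Big\langle\varphi_Q,\sum_{t>\ell}u_t\Big\rangle .
\]
The Fourier support of $u_t$ lies in $\xi_\bT-[0.15,0.85]/t$. Hence $a_3$ is supported in the tents $\mathbb T(I,\xi_\bT)$, where $I$ runs over a partition of $\R$ into translates of $I_\bT$. Fix one such tent.

Where $\ell|\zeta-\xi_\bT|\le1/100$, we have $a_3=\langle\varphi_Q,u\rangle$. On this region $|a_1a_2|\one_\cQ\,dQ$ projects to a Carleson measure in $(z,\ell)$ of norm $O(\sigma)$. So the region contributes
\[
\lesssim\sigma\int_{3I}M(\tc_I^{10}u)\lesssim\sigma|I|^{1/2}\|\tc_I^{10}u\|_2 .
\]
On the rest of the tent only $t\sim\ell$ occur in $a_3$, so $\int|a_3|^2\lesssim\sum_t\|\tc_I^{10}u_t\|_2^2$ there. At each point, one of $a_1,a_2$ is controlled by the quadratic part of its size and the other by its supremum. By Cauchy--Schwarz this region contributes $\lesssim\sigma|I|^{1/2}(\sum_t\|\tc_I^{10}u_t\|_2^2)^{1/2}$.

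Both weighted norms are $O(\tc_{I_\bT}(c(I))^5)$, and we sum over $I$.
\end{proof}

\section{Proof of Theorem \ref{local}}

Let $1/p=1-\epsilon$, so that $\|f_1\|_p\|f_2\|_p\le L\delta$ and $\|f_2\|_p\le L\delta_2$. Let $G$ be the set of $x\in G_0$ at which
\[
Mf_i\le L\delta_i\ \ (i=1,2),\qquad M\cC f_2\le L^2\delta_2,\qquad |T'''|\le L^3\delta .
\]
By the maximal theorem, the Carleson--Hunt theorem and Theorem \ref{lim}, we have $|[0,1]\setminus G|\lesssim1/L$. Fix $|g|\le\one_G$. We must bound $\int gT'$ and $\int gT''$ by $L^C\delta$. Below, $D$ is large depending on $\epsilon$.

\subsection*{The operator $T'$}
Let $\cG$ be as in Corollary \ref{goodB}. We first discard the parameters $Q\notin\cG$. For fixed $Q$ and $x$,
\[
\sum_{|I_P|\le\ell}|\langle\varphi_Q,\phi_P\rangle\phi_P(x)|\one_{\omega_{P_2}}(2N(x))\lesssim\ell^{-1}(1+|x-z|/\ell)^{-D},
\]
because a nonzero term has $2N(x)-\zeta\sim1/|I_P|$, so only $O(1)$ scales occur. The integral of the right side over $x\in G$ is $\lesssim(\ell/\dist(z,G))^{D-2}M\one_{[0,1]}(z)$. By Plancherel, $\ell\int|a_1a_2|\,d\zeta\lesssim M\one_{[0,1]}(z)$. Integrating against $dz\,d\ell/\ell$ over $\ell<\dist(z,G)/L$ gives $O(L^{2-D})=O(\delta)$.

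What is left of $\int gT'$ is
\[
\sum_P\langle B_\cG,\phi_P\rangle b_P-\sum_Pr_P^\cG b_P .
\]
Interpolating Corollary \ref{goodB} with Lemma \ref{standard2}(ii) gives $\|B_\cG\|_p\lesssim L^C\delta$. The model Carleson operator is bounded on $L^p$ (see \cite{gtt}), so the first sum is acceptable.

We bound the part of the second sum over $\bP_\eta$ in two ways. By \eqref{forest}, Lemma \ref{remainder} and Lemma \ref{standard2}(iii), it is $O(L^4\delta)$. Alternatively, take $\cE$ from Lemma \ref{standard2}(i) and write
\[
r_P^\cG=r_P^{\cG\setminus\cE}+\langle B_{\cG\cap\cE},\phi_P\rangle-\langle B_{\cG\cap\cE\cap\{\ell\ge|I_P|\}},\phi_P\rangle .
\]
The first term contributes $O(\sigma)$, by Lemma \ref{remainder} and \eqref{forest}. The second contributes $O(\eta^{1/2})$, by \eqref{forest} and Lemma \ref{standard2}(ii). The third contributes at most $\int_\cE|a_1a_2a_3|\lesssim\sigma^{-2}\eta^{1/2}$, by Lemma \ref{adjoint} and \eqref{tent}. Choosing $\sigma=\eta^{1/6}$, we conclude that
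\[
\Big|\sum_Pr_P^\cG b_P\Big|\lesssim\sum_\eta\min(L^4\delta,\eta^{1/6})\lesssim L^5\delta .
\]

\subsection*{The operator $T''$}
An estimate of this strength for a similar operator appears in \cite{mtt2}; here is a short proof for ours. We have $|w_P(x,N)|\lesssim M\cC f_2(x)\le L^2\delta_2$ for $x\in G$. So the tiles with $\dist(I_P,G)>L|I_P|$ contribute
\[
\lesssim L^2\sum_{\dist(I,G)>L|I|}\inf_IMf_1\int_G\tc_I^D\lesssim L^{4-D}\int Mf_1\,M\one_{[0,1]}\lesssim\delta .
\]
For the other tiles, $|w_P(x,\xi)|\lesssim L^3\delta_2\,\tc_{I_P}(x)^{-1}$ for all $x$ and $\xi$. Let $\bT$ be a tree of such tiles. If $P\in\bT$ and $N(x)\in\omega_{P_2}$, then
\[
w_P(x,N(x))=w_P(x,\xi_\bT)+(S_{N(x)}-S_{\xi_\bT})f_2(x).
\]
The last term is independent of $P$ and is $O(L^2\delta_2)$ on $G$, so it can be absorbed into $g$. The packets $\phi_Pw_P(\cdot,\xi_\bT)/(L^3\delta_2)$ have the required decay. When $\xi_\bT\in\omega_{P_2}$, their Fourier support lies in $2\xi_\bT-[0.15,4]/|I_P|$.

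Thus Lemma \ref{standard}(iii), and with it \eqref{forest}, holds for the coefficients in $T''$ with an extra factor $L^3\delta_2$. On these tiles $\size(\langle f_1,\phi_P\rangle)\lesssim L^2\delta_1$. Their total contribution is therefore
\[
\lesssim L^3\delta_2\sum_\eta\min(L^2\delta_1,\eta^{1/2})\lesssim L^6\delta .
\]
This proves Theorem \ref{local}, given Theorem \ref{key}.

\section{Kernel norms}

We now turn to Theorem \ref{key}. Fix $\nu\in[1,2]$ and let $\ell_k=\nu2^k$. A \emph{kernel sequence} $\bX=(X_k)_{k\in\Z}$ consists of bounded, compactly supported functions on $\R^2$, all but finitely many of them zero. Given three such sequences, put
\begin{gather*}
\lambda_k(y):=\int_{\R^3}X_k(x_1,x_2)Y_k(x_2,x_3)Z_k(x_3,x_1)\prod_{i=1}^3h_{\ell_k}(x_i-y_i)\,dx,\\
\Lambda_R(\bX,\bY,\bZ):=\sum_k\int_{|s|\le R}\int_{y_1+y_2+y_3=s\ell_k}|\lambda_k(y)|\,dy_1dy_2\,ds .
\end{gather*}
For intervals $I,J$, let $X[I,J]:L^2(J)\to L^2(I)$ be the operator with kernel $(|I||J|)^{-1/2}X$. We write $S^p$ for the Schatten class and $\mathcal N_k(E)$ for the $2^k$-neighborhood of a set $E$ in the supremum norm.

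\begin{definition}
The \emph{size} and the \emph{cost} of $\bX$ are
\[
\size_{S^p}(\bX):=\sup_k\sup_{|I|=|J|=2^k}\|X_k[I,J]\|_{S^p},\qquad
\cost(\bX):=\sum_k|\mathcal N_k(\{X_k\ne X_{k-1}\})| .
\]
For $A>0$, let $\|\bX\|_{p,A}$ be the infimum of
\[
\sum_j\size_{S^p}(\bX^j)\big(1+\cost(\bX^j)/A\big)^{1/2}
\]
over all finite decompositions $\bX=\sum_j\bX^j$.
\end{definition}

The size measures the kernels on a single square. The cost measures how often they change as the scale decreases, and $A$ plays the role of an area. The following is our main analytic tool.

\begin{proposition}\label{abstract}
Let $2\le p_1,p_2,p_3\le4$ with $\sum1/p_i>1$. Then for all $A>0$ and $R\ge1$,
\[
\Lambda_R(\bX,\bY,\bZ)\lesssim R^3A\,\|\bX\|_{p_1,A}\|\bY\|_{p_2,A}\|\bZ\|_{p_3,A}.
\]
\end{proposition}

We postpone the proof to Section \ref{last}, and first estimate these norms.

\section{Combinatorial lemmas}

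Let $\mathbf u=(u_k)$ be a sequence of functions on $\R^d$, where $d=1$ or $2$. We call it \emph{monotone, starting at $m$}, if $0\le u_{k-1}\le u_k\le1$ for $k\le m$, and $u_k=0$ for $k>m$ and for $k<-k_0$. It has \emph{$K$ changes} if, for every $j$ and every cube $S$ of side $2^j$,
\[
\sum_{k\le j}|\mathcal N_k(S\cap\{u_k\ne u_{k-1}\})|\le K|S| .
\]
The numbers of changes add under products. A sequence on $\R$ with $K$ changes has $O(K)$ changes when it is regarded as a function of $x_1$, of $x_2$, or of $\pm2x_1\pm x_2$ on $\R^2$. We write $\E_k$ for averaging over dyadic cubes of side $2^k$.

The first lemma is a stopping-time form of the Rademacher--Menshov decomposition.

\begin{lemma}\label{round}
Let $\mathbf u$ be monotone, starting at $m$, on a dyadic cube of side $2^m$. For $\eta>0$ and $k\le m$, put $t_k:=\sum_{k\le j\le m}\E_j(u_j-u_{j-1})$, $t_{m+1}:=0$, and
\begin{equation}\label{rounding}
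u_k^\eta:=\sum_{j\le m}(u_j-u_{j-1})\,\one\big\{\lfloor t_j/\eta\rfloor>\lfloor t_{k+1}/\eta\rfloor\big\}.
\end{equation}
\begin{enumerate}
\item[(i)] $\mathbf u^\eta$ is monotone and $\mathbf u^\eta\le\mathbf u^{\eta/2}\le\mathbf u$, with equality a.e.\ for small $\eta$.
\item[(ii)] $\E_k(u_k-u_k^\eta)\le\eta$.
\item[(iii)] For $k\le m$, one has $u_k^\eta=u_{k-1}^\eta$ outside the dyadic cubes of side $2^k$ on which $\lfloor t_k/\eta\rfloor\neq\lfloor t_{k+1}/\eta\rfloor$. On each such cube $u_k\not\equiv u_{k-1}$. The cubes of this kind, of all scales, inside a dyadic cube $S$ of side $2^j$ have total measure at most $|S|+\eta^{-1}\int_Su_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $t_k$ grows as $k$ decreases, and it is constant on dyadic cubes of side $2^k$. It grows strictly on those cubes where $u_k-u_{k-1}$ has positive integral, and there are finitely many of them. This gives (i). For (ii), note that
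\[
\E_k(u_k-u_k^\eta)=\E_k\sum_{j\le k}(t_j-t_{j+1})\one\big\{\lfloor t_j/\eta\rfloor=\lfloor t_{k+1}/\eta\rfloor\big\},
\]
and the sum telescopes to at most $\eta$. For (iii), a point of $S$ lies in at most $1+(t_{-k_0}-t_{j+1})/\eta$ of the cubes in question, and $\int_S(t_{-k_0}-t_{j+1})=\int_Su_j$.
\end{proof}

\begin{lemma}\label{additive}
Let $\mathbf u$ be a signed sum of $O(1)$ monotone sequences on $[0,1)$ starting at $0$. Suppose that $\E_k|u_k|\lesssim\eta\le1$ for all $k$. Let $X_k$ be the restriction of $u_k(\pm2x_1\pm x_2)$ to a fixed bounded square. Then $\|\bX\|_{3,1}\lesssim\eta^{1/6}$.
\end{lemma}

\begin{proof}
Define $\mathbf u^\eta$ by applying \eqref{rounding} to each summand. With $\eta_j:=2^{-j}\eta$, write
\[
\mathbf u=\mathbf u^{\eta_0}+\sum_{j\ge1}(\mathbf u^{\eta_j}-\mathbf u^{\eta_{j-1}}).
\]
The $j$-th term is bounded, its absolute value has averages $O(\eta_j)$, and its kernel sequence has cost $O(1/\eta_j)$. On a square of side $2^k$ the kernel has operator norm $O(\eta_j)$ by Schur's test, and $S^2$ norm $O(\eta_j^{1/2})$. Its $S^3$ norm is therefore $O(\eta_j^{2/3})$. Now sum $\eta_j^{2/3-1/2}$ over $j$.
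\end{proof}

\begin{definition}
A kernel $X\ge0$ is \emph{$(\theta,\kappa)$-spread} on a square $S$ if
\[
\int_{E\times E'}X\le\theta\,|E\times E'|^{1-\kappa}|S|^\kappa
\]
for all measurable product sets $E\times E'\subset S$.
\end{definition}

A kernel that is $(\theta,\kappa)$-spread on all dyadic squares of a given side is $(4\theta,\kappa)$-spread on all squares of that side.

\begin{lemma}\label{spread}
Let $0<\kappa\le\epsilon/2$ and $1/p=(1+\epsilon)/4$. Let $\bX$ be monotone, starting at $m$, supported in a square $S$ of side $2^m$, and with $K\ge1$ changes. Suppose that each $X_k$ is $(\theta,\kappa)$-spread on every square of side $2^k$. Suppose also that $X_k$ is supported in a product of two sets whose densities in every interval of length $2^k$ are at most $a$ and $b$ respectively. Then
\[
\|\bX\|_{p,|S|}\lesssim K^\kappa\theta^{1-\epsilon}(ab)^{(1-3\kappa)/2}.
\]
\end{lemma}

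\begin{proof}
We may assume that $\theta,a,b\le1$. First let $0\le F\le1$ be $(\theta,\kappa)$-spread on the unit square, with integral $\eta$. Writing functions as integrals of indicators of level sets and using Jensen's inequality, we get
\[
\iint F(x,y)u(x)v(y)\le\theta(\|u\|_1\|v\|_1)^{1-\kappa}\qquad\text{for }0\le u,v\le1 .
\]
Let $d(x):=\int F(x,y)\,dy$ and $d'(y):=\int F(x,y)\,dx$. Applying this inequality twice gives
\begin{align*}
\|F\|_{S^4}^4&=\int F(x,y)F(x',y)F(x',y')F(x,y')\\
&\le\theta\iint F(x,y)\big(d(x)d'(y)\big)^{1-\kappa}\le\theta^2\eta^{2-4\kappa}.
\end{align*}
Also $\|F\|_{S^2}^2\le\eta$. By H\"older's inequality,
\begin{equation}\label{sp}
\|F\|_{S^p}^2\le\theta^{1-\epsilon}\eta^{1-2\kappa}.
\end{equation}

The averages of $X_k$ on squares of side $2^k$ are at most $\eta_0:=\theta(ab)^{1-\kappa}$. Put $\eta_j:=2^{-j}\eta_0$. Using the dyadic grid of $S$, decompose $\bX$ into $\bX^0:=\bX^{\eta_0}$ and $\bX^j:=\bX^{\eta_j}-\bX^{\eta_{j-1}}$ for $j\ge1$. By Lemma \ref{round}, $0\le\bX^j\le\bX$, the averages of $\bX^j$ are $O(\eta_j)$, and $\cost(\bX^j)\lesssim\min(2^j,K)|S|$. So \eqref{sp} gives
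\[
\|\bX\|_{p,|S|}\lesssim\sum_j\big(\theta^{1-\epsilon}\eta_j^{1-2\kappa}\min(2^j,K)\big)^{1/2}\lesssim K^\kappa\big(\theta^{1-\epsilon}\eta_0^{1-2\kappa}\big)^{1/2}.
\]
This implies the claim.
\end{proof}

The last two lemmas produce sequences to which Lemma \ref{spread} applies.

\begin{lemma}\label{select}
Let $0\le X\le1$ be supported in finitely many dyadic unit squares, and let $\theta>0$ and $0<\kappa<1$. There are finitely many product sets $\mathcal R$, each contained in a dyadic square $S_{\mathcal R}$ of side $2^{k_{\mathcal R}}\in[2^{-k_0},1]$, and disjoint subsets $D_{\mathcal R}\subset\mathcal R$, with the following properties. First,
\[
\sum_{\mathcal R}\theta\,|\mathcal R|^{1-\kappa}|S_{\mathcal R}|^\kappa\le\int X .
\]
Second, let $\tau:=k_{\mathcal R}$ on $D_{\mathcal R}$ and $\tau:=-\infty$ elsewhere. Then for $-k_0\le k\le0$, the kernel $X\one\{\tau<k\}$ is $(\theta,\kappa)$-spread on every dyadic square of side $2^k$. If $\theta\ge1$, there are no sets $\mathcal R$.
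\end{lemma}

\begin{proof}
Go through $k=0,-1,\dots,-k_0$ and through the dyadic squares $S$ of side $2^k$. As long as some product set $\mathcal R\subset S$ violates spreadness for the current kernel, select it. Let $D_{\mathcal R}$ be the part of $\mathcal R$ not yet removed, and remove it. Each step removes mass greater than $\theta|\mathcal R|^{1-\kappa}|S|^\kappa$. This mass is at most $|\mathcal R|$, so $|\mathcal R|>\theta^{1/\kappa}|S|$. Hence the procedure stops.
\end{proof}

\begin{lemma}\label{principal}
Let $\mathcal R=\prod_{i\le d}E_i$ lie in a dyadic cube $S\subset\R^d$, and let $0<\kappa<1$. There is a family of dyadic cubes $S'\subset S$, called principal, and there are product sets $\mathcal R_k(S')=\prod_iE_{i,k}(S')\subset\mathcal R\cap S'$, defined for $2^k$ between $2^{-k_0}$ and the side of $S'$, with the following properties. Let $a_i(S')$ be the density of $E_i$ in the $i$-th side of $S'$.
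\begin{enumerate}
\item[(i)] For each $k$ with $2^k$ between $2^{-k_0}$ and the side of $S$, the sets $\mathcal R_k(S')$ partition $\mathcal R$ up to a null set.
\item[(ii)] The sequence $(\one_{E_{i,k}(S')})_k$ is monotone and has $O(1)$ changes. The set $E_{i,k}(S')$ has density $O(a_i(S'))$ in every interval of length $2^k$.
\item[(iii)] $\sum_{S'}\big(\prod_ia_i(S')\big)^{1-\kappa}|S'|\lesssim_\kappa|\mathcal R|^{1-\kappa}|S|^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Declare $S$ principal. The children of a principal cube $S'$ are the maximal dyadic subcubes for which some $E_i$ has density greater than $4a_i(S')$ in the $i$-th side. Let $E_{i,k}(S')$ be the part of $E_i$ in the $i$-th side of $S'$, with all dyadic subintervals of length at least $2^k$ and density greater than $4a_i(S')$ removed. Then (i) and (ii) hold. The children cover at most half of $S'$. So the sum in (iii) is $\lesssim\int_S(M\one_{\mathcal R})^{1-\kappa}$, and Kolmogorov's inequality applies.
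\end{proof}

\section{Proof of Theorem \ref{key}}\label{keyproof}

We may assume that $f_1,f_2\ge0$. Since $\int|\lambda_\ell(z,s)|\,dz\lesssim\delta/\ell$, the scales $k>0$ are acceptable. So from now on $-k_0\le k\le0$.

We allow $f_1,f_2$ to be replaced by sequences $\mathbf u,\mathbf v$, with $u_k,v_k$ used at the scale $\ell_k$. We write $\Lambda_R(\mathbf u,\mathbf v)$ for the corresponding left side of \eqref{crude}. Put $Z(x_3,x_1):=f_3(x_1-x_3)$.

\subsection*{Step 1: a crude bound}
Let $\mathbf u,\mathbf v$ be signed sums of $O(1)$ monotone sequences on $[0,1)$ starting at $0$. Suppose that $\E_k|u_k|\le\eta\le1$ for all $k$, or that the same holds for $\mathbf v$. Then
\begin{equation}\label{tail}
\Lambda_R(\mathbf u,\mathbf v)\lesssim R^3\eta^{1/6}.
\end{equation}
Indeed, the local form vanishes unless $|z|+|s|\ell_k\lesssim1$. Averaging over the choice of $y_2\in[0,1]$, we may therefore truncate all three kernels to a bounded square. Now apply Proposition \ref{abstract} with exponents $(3,3,2)$ and $A=1$, together with Lemma \ref{additive}. Taking $\eta=1$ proves \eqref{crude}.

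\subsection*{Step 2: lifting}
Put
\[
X(x_1,x_2):=f_1(2x_1+x_2)\one_{[0,1)}(x_1),\qquad Y(x_2,x_3):=f_2(-x_2-2x_3)\one_{[0,1)}(x_3).
\]
For kernels $X',Y'$ define
\[
\pi X'(t):=\int X'(u,t-2u)\,du,\qquad \pi'Y'(t):=\int Y'(-t-2u,u)\,du .
\]
Then $\pi X=f_1$ and $\pi'Y=f_2$. Let $Y'_{(w)}(x_2,x_3):=Y'(x_2-2w,x_3+w)$. We have
\[
\pi X'(2x_1+x_2)=\int X'(x_1+u,x_2-2u)\,du,\qquad \pi'Y'(-x_2-2x_3)=\int Y'_{(v)}(x_2,x_3)\,dv .
\]
Insert these formulas in the local form, translate by $u(1,-2,1)$, and put $w=v-u$. The pair $(z,u)$ then parametrizes the plane $y_1+y_2+y_3=s\ell_k$, and we obtain
\begin{equation}\label{lift}
\Lambda_L(\pi\bX',\pi'\bY')\lesssim\int_\R\Lambda_L(\bX',\bY'_{(w)},Z)\,dw .
\end{equation}

\subsection*{Step 3: atoms and the set $G_0$}
Let $i_0:=\lceil1/\epsilon\rceil$. For $0\le i\le i_0$ and $1\le n\le2i_0+2$, put
\[
\theta_i:=L^i\delta_1,\qquad \kappa_n:=3^{-n}\epsilon .
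\]
For $i\ge1$, apply Lemma \ref{select} to $X$ with parameters $(\theta_i,\kappa_n)$, and call the resulting function $\tau_{i,n}$. Since $\theta_{i_0}\ge1$, we have $\tau_{i_0,n}=-\infty$. For $i=0$, select instead the $O(1)$ dyadic unit squares that carry $X$, so that $\tau_{0,n}=0$ on them.

Apply Lemma \ref{principal}, with $\kappa=\kappa_n$, to each selected set. An \emph{atom} $\alpha$ of level $(i,n)$ is a selected set $\mathcal R$ together with one of its principal squares $S_\alpha$. Let $d_\alpha$ be the side of $S_\alpha$. Put $D_{\alpha,k}:=D_{\mathcal R}\cap\mathcal R_k(S_\alpha)$, which is empty if $2^k>d_\alpha$, and
\[
c_\alpha:=\theta_i\big(a_1(S_\alpha)a_2(S_\alpha)\big)^{1-\kappa_n}d_\alpha .
\]
The two lemmas give
\begin{equation}\label{atoms}
\one\{k\le\tau_{i,n}\}=\sum_{\alpha\text{ of level }(i,n)}\one_{D_{\alpha,k}},\qquad\sum_\alpha c_\alpha d_\alpha\lesssim\delta_1 .
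\end{equation}
Choose a point $z_\alpha$ in the image of $S_\alpha$ under $2x_1+x_2$, and let
\[
W_1(x):=\sum_\alpha c_\alpha\one\{|x-z_\alpha|\le60Ld_\alpha\},
\]
the sum being over atoms of all levels. Then $\int W_1\lesssim L\delta_1$.

Make the same construction for $Y$, with $\theta_i':=L^i\delta_2$ and the form $-x_2-2x_3$. This gives atoms $\beta$ and a function $W_2$. Define
\[
G_0:=\{x\in[0,1]:W_1(x)\le L^2\delta_1,\ W_2(x)\le L^2\delta_2\}.
\]
This set does not depend on $f_3$ or $\nu$, and its complement in $[0,1]$ has measure $O(1/L)$.

\subsection*{Step 4: a common parameter}
At each scale $k$, classify the points of the plane by the table $\omega=(\one\{k\le\tau_{i,n}\})_{i,n}$. This splits $X$ into $O(1)$ sequences
\[
X_k^\omega=X\one\{\tau^-<k\le\tau^+\},\qquad\tau^-:=\max_{\omega_{i,n}=0}\tau_{i,n},\quad\tau^+:=\min_{\omega_{i,n}=1}\tau_{i,n}.
\]
Split $Y$ in the same way, and fix one table for each.

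Let $i(n)$ be the largest $i$ such that $\omega_{i,n'}=1$ for some $n'\le n$. This function is nondecreasing and takes values in $[0,i_0-1]$. So there is an $n\le2i_0+1$ for which $i(n)=i(n+1)$ holds for \emph{both} tables. Fix this $n$, and put $i:=i(n)$ and $\kappa:=\kappa_{n+1}$. Then $\omega_{i,n'}=1$ for some $n'\le n$, while $\omega_{i+1,n+1}=0$. Hence $\tau^+\le\tau_{i,n'}$ and $\tau^-\ge\tau_{i+1,n+1}$.

It follows that $X_k^\omega$ is the difference of two sequences of the form
\begin{equation}\label{piece}
U_k\one\{k\le\tau_{i,n'}\},
\end{equation}
namely those with $U_k=X\one\{\tau^-<k\}$ and $U_k=X\one\{\max(\tau^-,\tau^+)<k\}$. In both cases $\mathbf U$ is monotone, and $U_k$ is $(L\theta_i,\kappa)$-spread on dyadic squares of side $2^k$.

The same holds for $Y$, with its own indices $i'$ and $n''\le n$, and with the same $\kappa$. It suffices to prove \eqref{sharp} for the images under $\pi$ and $\pi'$ of two such sequences.

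\subsection*{Step 5: reducing the number of changes}
Let $\eta:=\delta^6$, and let $t_k$ be the functions attached to $\pi\mathbf U$ by Lemma \ref{round}. Define $\tilde{\mathbf U}$ by \eqref{rounding}, with $U_j-U_{j-1}$ in place of $u_j-u_{j-1}$ and with $t_j$ evaluated at $2x_1+x_2$. Then $\tilde{\mathbf U}\le\mathbf U$ is monotone and has $O(\delta^{-6})$ changes. Moreover $\pi\tilde{\mathbf U}=(\pi\mathbf U)^\eta$.

Replace $\mathbf U$ by $\tilde{\mathbf U}$ in \eqref{piece}. The image of the error under $\pi$ is nonnegative and has averages at most $\eta$. Since $\one\{k\le\tau\}=1-\one\{k>\tau\}$, it is a signed sum of four monotone sequences. By \eqref{tail} it contributes $O(L^3\delta)$. We make the same replacement for $Y$.

By \eqref{atoms}, what remains of the first kernel is the sum of the monotone sequences $X_k^\alpha:=\tilde U_k\one_{D_{\alpha,k}}$ over the atoms of level $(i,n')$. Likewise, what remains of the second is a sum of sequences $\bY^\beta$.

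\subsection*{Step 6: a pair of atoms}
We claim that
\begin{equation}\label{pair}
\Lambda_L(\pi\bX^\alpha,\pi'\bY^\beta)\lesssim L^Cc_\alpha c_\beta\min(d_\alpha,d_\beta).
\end{equation}
By symmetry assume that $d_\alpha\le d_\beta$, so that only the scales $2^k\le d_\alpha$ occur. Let $E_1\times E_2$ and $E_2'\times E_3$ be the two selected sets, intersected with $S_\alpha$ and $S_\beta$. Let $a_1,a_2,a_2',a_3$ be the densities of these four sets in the corresponding sides. Let $E_{1,k}$ and $E_{3,k}$ be the sets from Lemma \ref{principal}.

Fix $w$ in \eqref{lift}. The variable $x_2$ is confined to $E_w:=E_2\cap(E_2'+2w)$. Put $\rho_w:=|E_w|/d_\alpha$. Apply Lemma \ref{principal} to $E_w$ in the second side of $S_\alpha$, with exponent $3\kappa$. We obtain principal intervals $J$, densities $\rho_J$ and sets $E_k(J)$, with
\begin{equation}\label{kolm}
\sum_J\rho_J^{1-3\kappa}|J|\lesssim\rho_w^{1-3\kappa}d_\alpha .
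\end{equation}
Fix $J$. Only the scales $2^k\le|J|$ occur for it, so $|x_1+x_2+x_3|\lesssim L|J|$. We may therefore split the form into $O(Ld_\alpha/|J|)$ pieces, each living on a cube $I_1\times J\times I_3$ of side $|J|$. On such a cube the three kernels can be taken to be
\[
X_k^\alpha\,\one_{E_k(J)}(x_2),\qquad Y_{(w),k}^\beta\,\one_{E_k(J)}(x_2),\qquad Z\,\one_{E_{3,k}}(x_3+w)\one_{E_{1,k}}(x_1).
\]

The first two satisfy the hypotheses of Lemma \ref{spread} with $K\lesssim\delta^{-6}$. Their spreadness constants are $O(L\theta_i)$ and $O(L\theta_{i'}')$. Their densities are $O(a_1),O(\rho_J)$ and $O(\rho_J),O(a_3)$ respectively. The third kernel has $S^2$ size $O((a_1a_3)^{1/2})$ and cost $O(|J|^2)$.

Apply Proposition \ref{abstract} with exponents $(p,p,2)$, where $1/p=(1+\epsilon)/4$, and with $A=|J|^2$. Since $K^{2\kappa}\lesssim L^6$ and $(\theta_i\theta'_{i'})^{-\epsilon}\le L$, each cube contributes
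\[
\lesssim L^C\theta_i\theta'_{i'}(a_1\rho_Ja_3)^{1-3\kappa}|J|^2 .
\]
Summing over the cubes and using \eqref{kolm}, we get
\[
\Lambda_L(\bX^\alpha,\bY^\beta_{(w)},Z)\lesssim L^C\theta_i\theta'_{i'}(a_1\rho_wa_3)^{1-3\kappa}d_\alpha^2 .
\]
The function $\rho_w$ is supported in an interval of length at most $d_\beta$, and $\int\rho_w\,dw=a_2a_2'd_\beta/2$. By Jensen's inequality, $\int\rho_w^{1-3\kappa}dw\lesssim(a_2a_2')^{1-3\kappa}d_\beta$. Finally, $3\kappa=\kappa_n\le\min(\kappa_{n'},\kappa_{n''})$, so
\[
\theta_i(a_1a_2)^{1-3\kappa}d_\alpha\le c_\alpha,\qquad\theta'_{i'}(a_2'a_3)^{1-3\kappa}d_\beta\le c_\beta .
\]
This proves \eqref{pair}.

\subsection*{Step 7: summation}
Suppose that a pair $(\alpha,\beta)$ contributes to \eqref{sharp}. Then some $x\in G_0$ satisfies $|x-z_\alpha|\le20Ld_\alpha$ and $|x-z_\beta|\le20Ld_\beta$. For each $\alpha$ that occurs, fix a point $x_\alpha\in G_0$ within $20Ld_\alpha$ of $z_\alpha$. Every partner $\beta$ of $\alpha$ with $d_\beta\ge d_\alpha$ then satisfies $|x_\alpha-z_\beta|\le60Ld_\beta$. By \eqref{pair} and \eqref{atoms}, the pairs with $d_\alpha\le d_\beta$ contribute
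\[
\lesssim L^C\sum_\alpha c_\alpha d_\alpha W_2(x_\alpha)\lesssim L^{C+2}\delta_1\delta_2 .
\]
The other pairs are symmetric. This proves Theorem \ref{key}, given Proposition \ref{abstract}.

\section{Proof of Proposition \ref{abstract}}\label{last}

By subadditivity and homogeneity, we may assume that each of the three sequences has size at most a small constant and satisfies $\size^2\cdot\cost\le A$. We must show that $\Lambda_R\lesssim R^3A$.

Let $I_i$ be the interval of length $\ell_k$ centered at $y_i$. Let $H$ be the operator on $L^2(I_i)$ of multiplication by $\mathrm{sgn}(x-y_i)$. Abbreviate $X=X_k[I_1,I_2]$, $Y=Y_k[I_2,I_3]$ and $Z=Z_k[I_3,I_1]$. These operators are contractions, and
\[
\lambda_k(y)=\tr(HXHYHZ).
\]
For a positive operator $W$, put $\Theta(W):=W(1+W)^{-1}$. The heart of the matter is an estimate involving only two of the kernels.

\begin{lemma}\label{dissipation}
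Let $n\ge1$, $U:=n^{2/p_1}X^*X$ and $V:=n^{2/p_2}YY^*$. Then
\[
\sum_k\int_{|s|\le R}\int_{y_1+y_2+y_3=s\ell_k}\tr\big(H\Theta(U)H\Theta(V)\big)\,dy_1dy_2\,ds\lesssim R^3nA .
\]
The same holds after a cyclic permutation of the three kernels.
\end{lemma}

\begin{proof}
For positive trace class $W$ define the energy
\[
\Phi(W):=\tr W-\log\det(1+W).
\]
It is convex, its differential is $\tr(\Theta(W)\,dW)$, and
\begin{equation}\label{phi}
\tr\Theta(W)^2\lesssim\Phi(W)\le\tr W^q\qquad(1\le q\le2).
\end{equation}
Put $\bar W:=(W+W')/2$ and $\Xi:=\frac12(1+\bar W)^{-1/2}(W-W')(1+\bar W)^{-1/2}$. The Jensen gap of $\Phi$ is
\[
\mathcal J(W,W'):=\tfrac12\Phi(W)+\tfrac12\Phi(W')-\Phi(\bar W)=-\tfrac12\log\det(1-\Xi^2)\ge\tfrac12\tr\Xi^2 .
\]
Adding the same positive operator to $W$ and $W'$ replaces $\Xi$ by $\Gamma\Xi\Gamma^*$ with $\Gamma$ a contraction, so it does not increase $\mathcal J$.

By a theorem of Sra \cite{sra}, the square root of $\log\det\frac{K+K'}2-\frac12\log\det(KK')$ is a metric on positive definite matrices. By finite rank approximation, $\mathcal J^{1/2}$ therefore satisfies the triangle inequality. Together with convexity, these facts give
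\begin{equation}\label{mixed}
\begin{split}
&\Phi(U+V)+\Phi(U'+V')-\Phi(U'+V)-\Phi(U+V')\\
&\qquad\le2\mathcal J(U+V,U'+V')\le4\mathcal J(U,U')+4\mathcal J(V,V').
\end{split}
\end{equation}

\emph{Halving the intervals.} Fix $k$ and keep the kernels $X_k,Y_k$ fixed. Write $\ell=\ell_k$, and regard $U=U(I_1,I_2)$ and $V=V(I_2,I_3)$ as functions of the intervals. Let $W:=U+V$.

Replacing $I_2$ by its half $I_2^\pm$ replaces $W$ by $W_\pm:=2\cdot\one_{I_2^\pm}W\one_{I_2^\pm}$. This operator has the same nonzero spectrum as $W\pm W^{1/2}HW^{1/2}$. For the latter pair, $\Xi=\Theta(W)^{1/2}H\Theta(W)^{1/2}$. Since $\Theta$ is operator monotone,
\[
\tfrac12\sum_\pm\Phi(W_\pm)-\Phi(W)\ge\tfrac12\tr(H\Theta(W)H\Theta(W))\ge\tfrac12\tr(H\Theta(U)H\Theta(V)).
\]
Next, $U$ is the average of its values on the two halves of $I_1$, and $V$ is the average of its values on the two halves of $I_3$. Pair $I_1^+$ with $I_3^-$ and $I_1^-$ with $I_3^+$, and use convexity. This pairing does not alter $y_1+y_3$.

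Let $E_\ell(s)$ and $D_\ell(s)$ be the integrals of $\Phi(U+V)$ and $\frac12\tr(H\Theta(U)H\Theta(V))$ over the plane $y_1+y_2+y_3=s\ell$, with intervals of length $\ell$. We have shown that
\begin{equation}\label{step}
E_\ell(s)+D_\ell(s)\le\tfrac12\sum_\pm E_{\ell/2}(2s\pm\tfrac12).
\end{equation}
The same two steps can be applied to $U$ alone and to $V$ alone. Let $e_\ell:=\int_{\R^2}\Phi(U)+\int_{\R^2}\Phi(V)$, integrating over the centers of squares of side $\ell$. Keeping the Jensen gap in the second step gives
\begin{equation}\label{single}
e_\ell+\mathcal D_k\le e_{\ell/2}.
\end{equation}
Here, with all intervals of length $\ell/2$,
\[
\mathcal D_k:=\int_{\R^2}\mathcal J\big(U(I_1,I_2),U(I_1+\tfrac\ell2,I_2)\big)+\int_{\R^2}\mathcal J\big(V(I_2,I_3),V(I_2,I_3+\tfrac\ell2)\big).
\]

\emph{Returning to the original plane.} Let $s,u\in\frac12+\Z$ and $v\in\R$, and work with intervals of length $\ell/2$. Integrate \eqref{mixed} over the plane with parameter $v-u$. Take for $U'$ the result of shifting $I_1$ by $u+s$ lengths, and for $V'$ the result of shifting $I_3$ by $u-s$ lengths. Both shifts are integers, so the triangle inequality for $\mathcal J^{1/2}$ gives
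\begin{equation}\label{return}
\sum_\pm E_{\ell/2}(v\pm u)\le\sum_\pm E_{\ell/2}(v\pm s)+C(u^2+s^2)\mathcal D_k .
\end{equation}
Let $\Delta(v):=(1-|v|)_+$. Put $\tilde E_\ell(s):=\sum_\pm\int E_\ell(v\pm s)\Delta(v)\,dv$, and define $\tilde D_\ell$ in the same way. We have
\[
\tfrac12\Delta(v/2)=\tfrac14\Delta(v-1)+\tfrac12\Delta(v)+\tfrac14\Delta(v+1).
\]
So for $s\in\frac12+\Z$, \eqref{step} bounds $\tilde E_\ell(s)+\tilde D_\ell(s)$ by a convex combination of values $\tilde E_{\ell/2}(u)$ with $u\in\frac12+\Z$ and $|u|\le2|s|+2$. By \eqref{return},
\begin{equation}\label{closed}
\tilde E_\ell(s)+\tilde D_\ell(s)\le\tilde E_{\ell/2}(s)+Cs^2\mathcal D_k .
\end{equation}

\emph{Changing the kernels.} At the scale $\ell_{k-1}$ we now replace $X_k$ by $X_{k-1}$, and then $Y_k$ by $Y_{k-1}$. Let $q:=p_1/2\in[1,2]$. Before and after the first replacement,
\[
\|U\|_{S^q}\lesssim n^{1/q}\size_{S^{p_1}}(\bX)^2 .
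\]
By \eqref{phi} and convexity, $\Phi(W)\lesssim n$ along the segment joining the two values of $W$. Since $q'\ge2$ and $0\le\Theta\le1$, it follows that $\|\Theta(W)\|_{S^{q'}}\lesssim n^{1/q'}$ on this segment. So $\Phi(W)$ changes by $O(n\size_{S^{p_1}}(\bX)^2)$, and it changes only when $(y_1,y_2)\in\mathcal N_k(\{X_k\neq X_{k-1}\})$.

Integrated over any one of the planes and summed over $k$, these errors are $O(nA)$. The same applies to $\bY$, and to the energies $e_\ell$.

All the energies are finite, and they vanish for large $|k|$. Summing \eqref{single} over $k$ therefore gives $\sum_k\mathcal D_k\lesssim nA$. Summing \eqref{closed} then gives $\sum_k\tilde D_{\ell_k}(s)\lesssim s^2nA$. The functions $\Delta(\cdot-s)$, $s\in\frac12+\Z$, form a partition of unity, so we finish by summing over $|s|\le R+1$.
\end{proof}

We can now conclude. For $j\ge0$, let $X^j$ be the part of the singular value decomposition of $X$ with singular values in $(2^{-(j+1)/p_1},2^{-j/p_1}]$. Define $Y^j$ and $Z^j$ in the same way, using $p_2$ and $p_3$. Expand the trace, and group the terms according to the smallest of the three indices, breaking ties in a fixed way. By cyclic symmetry it suffices to treat
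\[
\sum_{j\geq0}|\tr(HX'HY^jHZ')|,
\]
where $X'$ is the sum of the layers of $X$ with index $\geq j$ (or $>j$), and likewise for $Z'$.

Put $n:=2^j$, and let $\Pi$ and $\Pi'$ be the projections onto the ranges of $Y^j$ and $(Y^j)^*$. Then
\[
|\tr(HX'HY^jHZ')|\le n^{-1/p_2}\|X'H\Pi\|_{S^2}\|\Pi'HZ'\|_{S^2}.
\]
With $U,V$ as in Lemma \ref{dissipation}, we have $X'^*X'\le2n^{-2/p_1}\Theta(U)$ and $\Pi\le3\Theta(V)$. Hence
\[
\|X'H\Pi\|_{S^2}^2\lesssim n^{-2/p_1}\tr(H\Theta(U)H\Theta(V)).
\]
The factor $\|\Pi'HZ'\|_{S^2}^2$ obeys the analogous bound, with $n^{-2/p_3}$ and the pair $(Y,Z)$. By Cauchy--Schwarz and Lemma \ref{dissipation},
\[
\Lambda_R\lesssim R^3A\sum_{j\ge0}2^{j(1-1/p_1-1/p_2-1/p_3)}\lesssim R^3A .
\]
This proves Proposition \ref{abstract}, and with it Theorem \ref{main}. \qed

\end{document}
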